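# Relaxation to equilibrium for the quantum and classical BGK equations with arbitrary data

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every finite-energy solution of the Fermi–Dirac BGK equation on the torus converges exponentially to equilibrium. The constants depend on the data only through the conserved quantities, and vacuum and saturated regions are allowed. For the classical BGK equation on $\mathbb T^3$, every finite-entropy solution converges to the Maxwellian with the same mass, momentum and energy, but this convergence can fail to be exponential. In one and two space dimensions it is exponential for all bounded data. None of these results assumes smallness or a priori bounds on the hydrodynamic fields.

## 1. Introduction

### The equations

Let $1\le n\le d$, $x\in\mathbb T^n=\mathbb R^n/\mathbb Z^n$ and $v=(v',v'')\in\mathbb R^n\times\mathbb R^{d-n}$. We study
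$$
\partial_tf+v'\cdot\nabla_xf=\nu\,(F[f]-f),\qquad f(0)=f_0, \tag{1.1}
$$
for fermions ($\kappa=1$) and for classical particles ($\kappa=0$).

Call $g(v)$ *admissible* if $g\ge0$, $\kappa g\le1$ and $\int\langle v\rangle^2g\,dv<\infty$. Its moments are
$$
U[g]=(\rho,\rho u,e)=\int(1,v,|v|^2)g\,dv,\qquad p=\rho\sigma^2=\int|v-u|^2g\,dv=\min_w\int|v-w|^2g\,dv .
$$
Thus $\sigma$ is the thermal speed. We write $\rho[g]$, $e[g]$ when $g$ has to be specified.

The local equilibrium $F[g]=F_{U[g]}$ is the function
$$
\big(e^{a|v-u|^2+b}+\kappa\big)^{-1},\qquad a>0,\ b\in\mathbb R,
$$
with the same moments as $g$. We call these equilibria *regular*. There are two exceptional cases, in which $F[g]=g$: the vacuum $g=0$ and, for fermions, the *saturated* states, which are indicators of balls. Let $\mathcal U$ be the set of moments of admissible functions, and $\mathcal U^\circ$ the set of moments of regular equilibria.

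The collision frequency $\nu(t,x)$ may depend on $f$. We assume that it is measurable and that
$$
\omega(\rho(t,x))\le\nu(t,x)\le\nu_1, \tag{1.2}
$$
where $\omega\ge0$ is nondecreasing and positive on $(0,\infty)$. The main example is a constant.

Write $\|g\|_{L^1_2}=\iint\langle v\rangle^2|g|\,dx\,dv$. Put
$$
\bar U=(M,M\bar u,E)=\int U[f_0]\,dx,\qquad \mu=F_{\bar U}.
$$
If $\mu$ is zero or saturated, then $\int f_0\,dx=\mu$, which forces $f_0=\mu$. We therefore assume that $\mu$ is regular.

Let $h_0(y|z)=y\log(y/z)-y+z$. Set $h=h_0$ if $\kappa=0$, and $h(y|z)=h_0(y|z)+h_0(1-y|1-z)$ if $\kappa=1$. The relative entropy is
$$
H(g)=\iint h(g|\mu)\,dx\,dv,\qquad H(t)=H(f(t)),\qquad H_0=H(f_0).
$$

A *solution* is an admissible $f\in C([0,\infty);L^1_2)$ that satisfies (1.1) in distributions and has $H(t)$ locally bounded. The last condition is automatic for fermions, and for bounded classical data, by (2.4) and Lemma 3.2. Every solution conserves $\bar U$. In Section 9 we show that solutions exist for all admissible $f_0\in L^1_2$ with $H_0<\infty$ when $\nu$ is a continuous function of $U$.

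### Previous results

For fermions, Bae and Yun [1] proved global existence and exponential decay for small smooth perturbations of $\mu$ whose parameter satisfies $b>-\ln3$. Choi, Hwang and Song [3] constructed global solutions in $\mathbb R^3$ for arbitrary finite-energy data, and proved an H-theorem and the semiclassical limit. Their theorems do not concern long-time behaviour.

For the classical equation, global existence is due to Perthame [10]. Perthame and Pulvirenti [11] proved uniqueness and weighted $L^\infty$ bounds, which grow exponentially in time. The following is known about long-time behaviour.

- The compactness method of Desvillettes [4] gives convergence to some Maxwellian along sequences of times. It gives no rate and does not exclude loss of energy to infinite velocities.
- Bae, Ko, Lee and Yun [2] proved exponential decay for data of large amplitude and sufficiently small relative entropy.
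- Lee [7] proved exponential decay for large Perthame–Pulvirenti solutions on $\mathbb T^3$ under the hypothesis $\sup_{t,x}\rho<\infty$.

To our knowledge, all previous decay theorems for (1.1) assume either smallness or an unproved bound that is uniform in time.

### New results

**Theorem 1 (fermions).** *Let $\kappa=1$. There are $C,\lambda>0$, depending only on $d,\bar U,\omega,\nu_1$, such that every solution satisfies*
$$
H(t)+\|f(t)-\mu\|_{L^1_2}^2\le Ce^{-\lambda t}H_0\qquad(t\ge0). \tag{1.3}
$$

**Theorem 2 (classical particles).** *Let $\kappa=0$.*

**(a)** *If $n\le4$, every solution satisfies $\|f(t)-\mu\|_{L^1_2}\to0$ as $t\to\infty$.*

**(b)** *Let $f_0\in L^\infty$. If $n\le2$, every solution is bounded uniformly in time and satisfies (1.3), with constants that depend also on $\|f_0\|_\infty$. If $n\ge3$, the same holds provided $\{\rho(t)^{n/2}\}_{t\ge0}$ is uniformly integrable. The constants then depend also on its modulus of uniform integrability.*

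**(c)** *Let $n=d=3$ and $\nu=1$. There is a datum with finite entropy and finite moments of all orders for which every solution satisfies $\|f(t)-\mu\|_{L^1}\ge ct^{-2}$ for all large $t$.*

By (c), Theorem 1 is false without the exclusion principle. On $\mathbb T^3$, part (b) weakens Lee's hypothesis to a bound on $\rho$ in $L^\infty_tL^r_x$ for any $r>3/2$.

**Theorem 3 (strong norms).** *In the setting of Theorem 1 or Theorem 2(b), suppose $\langle v\rangle^qf_0\in L^\infty$ for some $q>d+2$.*

1. *There are $C,\lambda'>0$ such that $\|\langle v\rangle^q(f(t)-\mu)\|_\infty\le Ce^{-\lambda't}$.*
2. *Suppose also that $\nu=\nu(U)$ is smooth on $\mathcal U^\circ$, and that $f_0(1-\kappa f_0)\ge c>0$ on $\mathbb T^n\times B$ for some ball $B$. Then the solution is unique.*
3. *Suppose in addition that $f_0$ is smooth, with all derivatives rapidly decreasing in $v$. Then $f$ is smooth, and every derivative of $f-\mu$ decays exponentially in $L^\infty$ with every polynomial weight.*

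We do not treat unbounded frequencies such as $\nu=\rho$, which the perturbative results [1, 2] allow. We also do not decide whether the convergence in Theorem 2(a) is exponential for all *bounded* data when $n=3$.

### Method

We sort particles by the time and place of their last collision. Splitting Duhamel's formula into short and long flights is familiar from the $L^2$–$L^\infty$ method [6].

The main observation is Lemma 3.1. The Perthame–Pulvirenti bound for $F[f]$ needs control of only a *part* of $f$ that carries a fixed fraction of the energy. Consequently, a region where $F[f]$ is very large must be fed by very recent collisions in other such regions, and it dies out. This gives a Gaussian upper bound up to an exponentially small remainder, in the spirit of the decomposition theorem of [9]. We then use the mixing of free transport over finite time windows; see [7] for a related argument.

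Classical particles can also form cold dense clusters, which disperse slowly. Section 6 controls them through the entropy they produce against the surrounding gas.

## 2. Equilibria and entropy

The classification of fermionic equilibria is due to Lu [8]; see also [3]. We recall the argument in any dimension.

By the bathtub principle, $\rho/\sigma^d$ is maximal among admissible functions exactly for indicators of balls. For regular equilibria this ratio depends only on $b$, and does so continuously. It tends to $0$ as $b\to\infty$ and to the maximal value as $b\to-\infty$. Hence $F[g]$ exists.

If two regular equilibria have the same moments, then $h(F_1|F_2)+h(F_2|F_1)$ has integral zero, because it is $F_1-F_2$ times a combination of $1,v,|v|^2$. Hence $F[g]$ is unique.

**Lemma 2.1.** *With constants depending only on $d$, every nonzero equilibrium satisfies*
$$
c\rho\sigma^{-d}\mathbf 1_{|v-u|\le c\sigma}\le F_U(v)\le C\rho\sigma^{-d}e^{-c|v-u|^2/\sigma^2}. \tag{2.1}
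$$
*The map $U\mapsto F_U$ is continuous from $\mathcal U$ to $L^1(\langle v\rangle^2dv)$. The set $\mathcal U^\circ$ is open, and on it the map is smooth with values in the Schwartz class.*

*Proof.* If $\kappa=0$ or $b\ge-1$, then $F_U$ is comparable to $e^{-b-a|v-u|^2}$. If $\kappa=1$ and $b<-1$, put $r^2=-b/a$. Then
$$
\tfrac12\mathbf 1_{|v-u|\le r}\le F_U\le e^{1-|v-u|^2/r^2}.
$$
The same holds for a saturated state of radius $r$. In every case, $F_U$ lies between $c\ell\mathbf 1_{|v-u|\le r}$ and $C\ell e^{-|v-u|^2/r^2}$ for some $\ell,r>0$. Thus $\rho\asymp\ell r^d$ and $\sigma\asymp r$, which gives (2.1).

Suppose $U_j\to U\ne0$ in $\mathcal U$. Along a subsequence, $b_j$ converges in $[-\infty,\infty)$, where $-\infty$ stands for saturation, and $F_{U_j}$ converges a.e. to an equilibrium. By (2.1) and dominated convergence, the limit is $F_U$ and the convergence is in norm. Continuity at $0$ is clear.

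Finally, the Jacobian of $U$ with respect to the coefficients of $1,v,|v|^2$ in the exponent is a definite matrix. The inverse function theorem gives the last assertion. ∎

Put $\Phi(U)=\int h(F_U|\mu)\,dv$ and $\mathcal D(g)=\int h(g|F[g])\,dv$, with $\mathcal D=0$ in the exceptional cases. Since $g$ and $F[g]$ have the same moments,
$$
\int h(g|\mu)\,dv=\mathcal D(g)+\Phi(U[g]). \tag{2.2}
$$
We shall use the elementary inequalities
$$
h(y|z)\ge h_0(y|z)\ge(\sqrt y-\sqrt z)^2, \tag{2.3}
$$
$$
h(y|\mu(v))\le C_L\big(\langle v\rangle^2y+\mu(v)\big)\quad\text{if }y\le L. \tag{2.4}
$$
Near $\bar U$, the function $\Phi$ is smooth and nonnegative, and $\Phi(\bar U)=0$. Together with (2.4), this gives
$$
\Phi(U)\le C_L\min\big(|U-\bar U|,|U-\bar U|^2\big)\quad\text{if }F_U\le L. \tag{2.5}
$$
Arguing separately near $\bar U$ and away from it, we also get
$$
\int\langle v\rangle^2|F_U-\mu|\,dv\le C|U-\bar U|\qquad(U\in\mathcal U). \tag{2.6}
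$$

Call a bounded family in $L^1_2$ *tight* if $\iint_{|v|>R}|v|^2|g|\to0$ uniformly as $R\to\infty$. By the de la Vallée-Poussin argument, this is equivalent to a uniform bound on $\iint\Theta(|v|^2)|g|$ for some $\Theta$ with $\Theta(0)=0$ and with $\Theta'\ge0$ concave and increasing to infinity. Such a $\Theta$ is convex and satisfies $\Theta(\ell r)\le\ell^2\Theta(r)$ for $\ell\ge1$. By (2.1) and Jensen's inequality,
$$
\int\Theta(|v|^2)F[g]\,dv\le C\rho\,\Theta(e/\rho)\le C\int\Theta(|v|^2)g\,dv. \tag{2.7}
$$

### Duhamel's formula and the H-theorem

From now on $f$ is a solution and $F=F[f]$. Define
$$
w_s=\exp\Big(-\int_0^s\nu(t-r,x-rv')\,dr\Big),\qquad
\mathcal T\Psi(t,x,v)=\int_0^tw_s\,(\nu\Psi)(t-s,x-sv',v)\,ds .
$$
Then
$$
f=f_{\rm in}+\mathcal TF,\qquad f_{\rm in}=w_t\,f(0,x-tv',v),\qquad w_t+\mathcal T1=1. \tag{2.8}
$$
So $f$ is a convex combination of the datum and earlier values of $F$.

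Along almost every characteristic, $\dot f=\nu(F-f)$. Hence $\frac d{dt}j(f)\le\nu(j(F)-j(f))$ for every convex Lipschitz $C^1$ function $j$. Approximate $h(\cdot|\mu(v))$ from below by truncating its derivative. Monotone convergence and (2.2) give the H-theorem in the form used in [3]:
$$
H(t_2)+\int_{t_1}^{t_2}\!\!\int\nu\,\mathcal D(f)\,dx\,dt\le H(t_1). \tag{2.9}
$$
We write $D(t)=\int\mathcal D(f(t))\,dx$.

## 3. Basic estimates

### Controlling the equilibrium by a part of the distribution

For $q=0$ or $q>d+2$, let $|g|_q=\operatorname{ess\,sup}_v|v|^q|g(v)|$. Put $m_0=\rho$, and $m_q=e$ for $q>d+2$. Define
$$
N_q(g)=\rho\sigma^{-d}(e/\rho)^{q/2}=e^{q/2}\,p^{-d/2}\,\rho^{(d+2-q)/2}.
$$
By (2.1),
$$
|F[g]|_q\le CN_q(g). \tag{3.1}
$$

**Lemma 3.1.** *There is $K_q\ge1$ such that, if $g$ is admissible, $0\le g_1\le g$ and $m_q[g]\le3m_q[g_1]$, then*
$$
|F[g]|_q\le K_q|g_1|_q .
$$

*Proof.* We may assume $g\neq0$. We have $\rho[g]\ge\rho[g_1]$, and $p[g]\ge p[g_1]$ by the variational formula for $p$. The exponent of $\rho$ in $N_q$ is negative when $q>d+2$. In both cases, therefore, $N_q(g)\le CN_q(g_1)$.

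It remains to show that $N_q(g_1)\le CA$, where $A=|g_1|_q$. This is the estimate of [11], which we reprove. All moments below are those of $g_1$.

By Chebyshev's inequality, $B(u,2\sigma)$ carries at least $3/4$ of the mass. This settles $q=0$.

Let $q>d+2$ and $V^2=e/\rho$. Splitting the energy at $|v|=V/2$ gives $e\le e/4+CAV^{d+2-q}$, so $\rho V^{q-d}\le CA$. This is enough if $\sigma\ge V/4$. If $\sigma<V/4$, then $|v|\ge V/4$ on $B(u,2\sigma)$, and so $\rho\le CAV^{-q}\sigma^d$. ∎

As a first application, the bounds of [11] hold for every solution.

**Lemma 3.2.** *If $|f_0(x,\cdot)|_q\le A_0$ for a.e. $x$, then a.e.*
$$
|f(t,x,\cdot)|_q\le A_0e^{K_q\nu_1t},\qquad |F(t,x,\cdot)|_q\le A(t):=K_qA_0e^{K_q\nu_1t}.
$$

*Proof.* Let $\mathcal B=\{(t,x):|F|_q>A(t)\}$, with time sections $\mathcal B_t$. Put $g_2=\mathcal T(\mathbf 1_{\mathcal B}F)$ and $g_1=f-g_2$. Then
$$
|g_1|_q\le A_0+\nu_1\int_0^tA=A(t)/K_q.
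$$
By Lemma 3.1, on $\mathcal B$ we must have $m_q[f]>3m_q[g_1]$, and hence $m_q[f]\le2m_q[g_2]$. So the bounded function $Y(t)=\int_{\mathcal B_t}m_q[f]\,dx$ satisfies $Y(t)\le2\nu_1\int_0^tY$. Therefore $Y=0$, the set $\mathcal B$ is null, and $f=g_1$. ∎

### Dispersion

For $s>0$, the image of $\psi(v)\,dv$ under $v\mapsto sv'\in\mathbb T^n$ has density
$$
\Lambda_s[\psi](z)=s^{-n}\sum_{k\in\mathbb Z^n}\int\psi\Big(\frac{z+k}s,v''\Big)\,dv''.
$$
The change of variables $y=x-sv'$ gives
$$
\int\Psi(x-sv',v)\,dv=\int_{\mathbb T^n}\Lambda_s[\Psi(y,\cdot)](x-y)\,dy. \tag{3.2}
$$
Now $\Lambda_s$ is a Riemann sum of mesh $1/s$. In one dimension, such a sum for a Gaussian of height $1$ and width $\sigma$ is at most $C(\sigma+1/s)$. So (2.1) gives
$$
\Lambda_s[F_U]\le C\rho\big(1+(s\sigma)^{-n}\big),\qquad
\Lambda_s[|v|^2F_U]\le Ce\big(1+(s\sigma)^{-n}\big). \tag{3.3}
$$
For any $w\in\mathbb R^d$, the ball $B(u,c\sigma)$ contains a ball of radius $c\sigma/4$ at distance at least $c\sigma/2$ from $w$. Counting lattice points in this ball, we find $c_0,C_0>0$ such that
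$$
\Lambda_s[\mathbf 1_{|v-w|\ge c_0\sigma}F_U]\ge c_0\rho\qquad\text{if }s\sigma\ge C_0. \tag{3.4}
$$

**Lemma 3.3 (the vacuum fills).** *There are $t_*,r_*,\rho_*>0$ such that, for $t\ge t_*$ and a.e. $x$,*
$$
\int_{|v-w|\ge r_*}f(t,x,v)\,dv\ge\rho_*\qquad\text{for all }w\in\mathbb R^d. \tag{3.5}
$$
*They depend only on $d,\bar U,\omega,\nu_1$ and, if $\kappa=0$, on an upper bound for $H_0$.*

*Proof.* We first find $\sigma_1>0$ such that, at every time, the set $\{\rho\ge M/4,\ \sigma\ge\sigma_1\}$ carries mass at least $M/2$. The set $\{\rho<M/4\}$ carries mass at most $M/4$.

For fermions, (2.1) and $F\le1$ give $\sigma\ge c\rho^{1/d}$, which is enough. For $\kappa=0$, the formula for the relative entropy of two Gaussians gives
$$
\Phi(U)\ge d\rho\big(\log(\bar\sigma/\sigma)-\tfrac12\big),
$$
where $\bar\sigma$ is the thermal speed of $\mu$. Since $\Phi\ge0$ and $\int\Phi\,dx\le H_0$, the set $\{\sigma<\sigma_1\}$ carries mass at most $M/4$ if $\sigma_1$ is small.

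Put $t_*=C_0/\sigma_1+1$ and $r_*=c_0\sigma_1$. In (2.8), keep only the flights of duration $s\in[t_*-1,t_*]$ that start in the set just found. By (3.2) and (3.4), inequality (3.5) holds with $\rho_*=c_0\,\omega(M/4)e^{-\nu_1t_*}M/2$. ∎

### Mixing

Let $S(t)g=g(x-tv',v)$. For a Gaussian $G(v)\ge\mu(v)$, put $\|g\|_G^2=\iint g^2/G$. The flow $S(t)$ preserves this norm and the $L^1_2$ norm. For $y,z\ge0$,
$$
\frac{|\min(y,G)-\min(z,G)|^2}{G}\le4(\sqrt y-\sqrt z)^2. \tag{3.6}
$$

**Lemma 3.4.** *Let $g(x,v)$ be admissible, with $\int U[g]\,dx=\bar U$. Then $U[S(t)g]-\bar U=\alpha+\beta$, where*
$$
\int_{\mathbb R}\!\int|\alpha|^2\,dx\,dt\le C_GH(g),\qquad \sup_t\int|\beta|\,dx\le C\|(g-G)_+\|_{L^1_2},
$$
*and $C$ does not depend on $G$.*

*Proof.* Let $\gamma=\min(g,G)-\mu$ and $\bar\gamma=\int\gamma\,dx$. Set
$$
\alpha=U[S(t)(\gamma-\bar\gamma)],\qquad \beta=U[\bar\gamma]+U[S(t)(g-G)_+].
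$$
Since $U[\bar\gamma]=-\int U[(g-G)_+]\,dx$, the bound on $\beta$ holds.

The bound on $\alpha$ is the computation behind the $L^2$ averaging lemma [5]. Let $\phi=(1,v,|v|^2)$. The Fourier coefficient of $\alpha$ at $k\ne0$ is
$$
\int e^{-2\pi itk\cdot v'}\hat\gamma(k,v)\phi(v)\,dv=\int_{\mathbb R} e^{-2\pi it|k|z}J_k(z)\,dz,
$$
where $J_k(z)$ is the integral of $\hat\gamma(k,\cdot)\phi$ over the hyperplane $k\cdot v'=|k|z$. The integrals of $|\phi|^2G$ over hyperplanes are uniformly bounded. By Plancherel in $t$ and Cauchy–Schwarz on each hyperplane,
$$
\int|\hat\alpha(t,k)|^2dt=\frac1{|k|}\int|J_k|^2dz\le C_G\int\frac{|\hat\gamma(k,v)|^2}{G}\,dv .
$$
Sum over $k$, and note that $\|\gamma\|_G^2\le4H(g)$ by (2.3) and (3.6). ∎

### Conventions for Sections 4–6

We move the time origin to $t_*$ and use (2.8) from there. The initial interval is covered by (2.9) and Lemma 3.2. Thus (3.5) holds for all $t\ge0$, and
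$$
\rho\ge\rho_*,\qquad p\ge p_*:=\rho_*r_*^2,\qquad \nu\ge\nu_0:=\omega(\rho_*),\qquad \int_0^\infty D\,dt\le H_0/\nu_0. \tag{3.7}
$$
In particular $w_s\le e^{-\nu_0s}$. Fix
$$
q=d+3,\qquad K=\max(K_0,K_q),\qquad \delta=(12K\nu_1)^{-1}.
$$
By (3.1) and (3.7),
$$
|F|_q\le Ce^{q/2},\qquad |F|_0\le C\rho^{1+d/2}. \tag{3.8}
$$
Write $\mathcal T=\mathcal T^<+\mathcal T^>$ according to whether $s<\delta$ or $s\ge\delta$.

## 4. Bounded solutions relax exponentially

In this section $\kappa$ is $0$ or $1$, and we assume that $f,F\le L$ for all times. For fermions this holds with $L=1$. Constants may depend on $L$ and on the quantities listed in Lemma 3.3.

**Proposition 4.1.** *There is a Gaussian $G\ge\mu$, depending only on these quantities, such that*
$$
\|(F(t)-G)_+\|_{L^1_2}+\|(f(t)-G)_+\|_{L^1_2}\le CH_0e^{-\nu_0t/2}.
$$

*Proof.* Let $\bar a$ be the parameter $a$ of $\mu$, and put $G_0=\mu\exp(2+\bar a|v-\bar u|^2/2)$. This function is bounded by a Gaussian. If $y>G_0$, then $h(y|\mu)\ge y(\log(y/\mu)-1)\ge c\langle v\rangle^2y$. Hence, for admissible $g$,
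$$
\|g\mathbf 1_{g>G_0}\|_{L^1_2}\le CH(g). \tag{4.1}
$$
Accordingly, split $f_{\rm in}=f^\flat+f^\sharp$ into nonnegative parts with $f^\flat\le G_0$ and $\|f^\sharp(t)\|_{L^1_2}\le CH_0e^{-\nu_0t}$.

Let $\mathcal B=\{|F|_q>A\}$, with $A$ to be chosen. Write $f=g_1+g_2+g_3$, where
$$
g_1=\mathcal T^<(\mathbf 1_{\mathcal B^c}F),\qquad g_2=f^\flat+\mathcal T^>F,\qquad g_3=f^\sharp+\mathcal T^<(\mathbf 1_{\mathcal B}F).
$$
By (2.1), $\sigma\ge c(\rho_*/L)^{1/d}$. So (3.2), (3.3) and conservation of energy give the pointwise bound $e[g_2]\le C_1$, with $C_1$ independent of $A$.

At each $(t,x)$, one of the three parts carries at least a third of the energy.

- If $g_1$ does, Lemma 3.1 gives $|F|_q\le K\nu_1\delta A\le A$.
- If $g_2$ does, (3.8) gives $|F|_q\le C(3C_1)^{q/2}$. We take this number as $A$.

Therefore $e\le3e[g_3]$ on $\mathcal B$. The function $Y(t)=\int_{\mathcal B_t}e\,dx\le E$ then satisfies
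$$
Y(t)\le3\|f^\sharp(t)\|_{L^1_2}+3\nu_1\int_{(t-\delta)_+}^tY(\tau)\,d\tau. \tag{4.2}
$$
Since $3\nu_1\delta e^{\nu_0\delta}<1/2$, taking the supremum of $e^{\nu_0t}Y(t)$ over bounded intervals gives $Y(t)\le CH_0e^{-\nu_0t}$. The mass in $\mathcal B_t$ obeys the same bound, because $\rho\le e/\sigma^2\le Ce$.

Outside $\mathcal B$ we have $F\le\min(L,A|v|^{-q})$, so $|u|^2+\sigma^2=e/\rho\le C$. By (2.1), $F\le G$ there for a fixed Gaussian $G$, which we take to be at least $G_0$. This proves the estimate for $F$.

By (2.8), $(f-G)_+\le f^\sharp+\mathcal T(F-G)_+$. The $L^1_2$ norm of the right side is at most $CH_0(1+t)e^{-\nu_0t}$. ∎

**Proposition 4.2.** *Estimate (1.3) holds.*

*Proof.* Fix a window $I=[t_0,t_0+T]$ and put $\varepsilon=H_0e^{-\nu_0t_0/2}$. For $t\in I$,
$$
f(t)=S(t-t_0)f(t_0)+\int_{t_0}^tS(t-\tau)\big[\nu(F-f)(\tau)\big]\,d\tau. \tag{4.3}
$$
Apply Lemma 3.4 to the first term. In the second, write
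$$
F-f=\big[\min(F,G)-\min(f,G)\big]+\big[(F-G)_+-(f-G)_+\big].
$$
By (2.3) and (3.6), the first bracket has $\|\cdot\|_G^2\le4D$. Proposition 4.1 controls the second. Since $\|U[g]\|_{L^2_x}\le C\|g\|_G$, we obtain $U[f]-\bar U=\alpha+\beta$ on $I$, with
$$
\int_I\!\int|\alpha|^2\le CH(t_0)+CT^2\int_ID,\qquad \int_I\!\int|\beta|\le CT\varepsilon .
$$
Here $C$ is independent of $T$ and $t_0$.

By (2.5), $\Phi(U[f])\le C(|\alpha|^2+|\beta|)$. Using (2.2) and (2.9),
$$
TH(t_0+T)\le\int_IH\le C_2H(t_0)+C_T\big(H(t_0)-H(t_0+T)\big)+C_T\varepsilon,
$$
where $C_2$ is independent of $T$. Choose $T=2C_2$. Then
$$
H(t_0+T)\le\theta H(t_0)+CH_0e^{-\nu_0t_0/2},\qquad \theta=\frac{C_2+C_T}{2C_2+C_T}<1 .
$$
Iteration and monotonicity give $H(t)\le Ce^{-\lambda t}H_0$.

Finally, (3.6) and (4.1) give $\|f-\mu\|_{L^1_2}\le C(\sqrt H+H)$, and $H\le C$ by (2.4). ∎

Taking $L=1$ proves **Theorem 1**.

## 5. Proof of Theorem 2(b)

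By Section 4, it suffices to bound $f$ and $F$ uniformly in time. Put
$$
\eta(R)=\sup_t\frac1R\int\rho\min(\rho,R)^{n/2}\,dx .
$$
We claim that $\eta(R)\to0$ as $R\to\infty$. If $n=1$, then $\eta(R)\le MR^{-1/2}$. If $n\ge2$, then
$$
\eta(R)\le\sup_t\int\rho^{n/2}\min(\rho/R,1)\,dx,
$$
which tends to zero when $\rho^{n/2}$ is uniformly integrable. For $n=2$ this integrability follows from $\int h_0(\rho|M)\,dx\le H_0$. For $n\ge3$ it is assumed.

Let $A_*$ be the bound on $f$ at the new time origin given by Lemma 3.2. Let $A$ be the essential supremum of $F$ up to time $T$, which is finite by the same lemma. Put $R=A^{2/(d+2)}$.

We have $\sigma^{-2}=\rho/p\le\rho/p_*$. Also, (2.1) gives $A\ge c\rho\sigma^{-d}\ge cp_*\sigma^{-d-2}$. Hence $\sigma^{-2}\le C\min(\rho,R)$, and (3.2)–(3.3) give
$$
\rho[\mathcal T^>F]\le C\big(1+R\eta(R)\big).
$$

Consider a point $(t,x)$. If $f_{\rm in}+\mathcal T^<F$ carries at least a third of the mass there, Lemma 3.1 gives $|F|_0\le KA_*+A/12$. Otherwise $\rho\le2\rho[\mathcal T^>F]$, and (3.8) gives $|F|_0\le C+C\eta(R)^{1+d/2}A$. Thus
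$$
A\le C+\Big(\frac1{12}+C\eta\big(A^{2/(d+2)}\big)^{1+d/2}\Big)A.
$$
Since $\eta\to0$, this bounds $A$ independently of $T$. By (2.8), $f\le\max(A_*,A)$. ∎

## 6. Proof of Theorem 2(a)

Now $\kappa=0$, $n\le4$, and $f$ is any solution. The main task is to prove that $\{f(t)\}_{t\ge0}$ is tight.

### Step 1. Cold regions produce entropy

Let $y$ and $z$ be the masses of $f$ and $F$ in $\{|v-u|\ge r_*\}$. By (3.5), $y\ge\rho_*$. By (2.1), $z\le C\rho\exp(-3c_1/\sigma^2)$ for some $c_1>0$. Jensen's inequality gives
$$
\mathcal D(f)\ge y\big(\log(y/z)-1\big).
$$
So at every point where $\sigma$ is small enough, either $\rho\ge\exp(c_1/\sigma^2)$ or $\mathcal D(f)\ge c\sigma^{-2}$. For small $r$, the set $Z(t,r)=\{x:\sigma(t,x)<r\}$ therefore satisfies
$$
|Z(t,r)|\le Cr^2D(t)+\int_{Z(t,r)}\rho\,e^{-c_1/\sigma^2}dx\le Cr^2D(t)+Me^{-c_1/r^2}. \tag{6.1}
$$

### Step 2. Three regions

Let $\sigma_0\in(0,1)$ be small. Until the end of Step 4, constants are independent of $\sigma_0$ and $T$, and $N$ denotes various exponents that depend only on $d$.

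Divide space-time into the cold set $\mathcal C=\{\sigma<\sigma_0\}$ and its complement $\mathcal W$. Divide $\mathcal W$ further into
$$
\mathcal G=\mathcal W\cap\{|F|_q\le A\},\qquad \mathcal B=\mathcal W\cap\{|F|_q>A\}.
$$
For each of these sets $\mathcal X$, put $f_{\mathcal X}=\mathcal T(\mathbf 1_{\mathcal X}F)$, and define $f^<_{\mathcal X}$ and $f^>_{\mathcal X}$ in the same way.

By (3.2)–(3.3), $e[f^>_{\mathcal W}]\le C\sigma_0^{-n}$. Apply the argument of Proposition 4.1 to the three parts in
$$
f=f^<_{\mathcal G}+f^>_{\mathcal W}+\big(f_{\rm in}+f_{\mathcal C}+f^<_{\mathcal B}\big).
$$
With $A=C\sigma_0^{-nq/2}$, it gives
$$
e\le3e\big[f_{\rm in}+f_{\mathcal C}+f_{\mathcal B}^<\big]\quad\text{on }\mathcal B. \tag{6.2}
$$
By (2.1), $|F|_q\ge c\sigma^q|F|_0$. Hence
$$
\mathbf 1_{\mathcal G}F\le C\sigma_0^{-N}\langle v\rangle^{-q},\qquad f_{\mathcal G}\le C\sigma_0^{-N}\langle v\rangle^{-q}. \tag{6.3}
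$$

Let $d\pi=\nu\,dx\,dt$ on $[0,T]\times\mathbb T^n$. The function $\mathcal T\Psi$ solves $(\partial_t+v'\cdot\nabla_x+\nu)\mathcal T\Psi=\nu\Psi$ with zero datum. So for $\Psi\ge0$ and $\varphi=\varphi(v)\ge0$,
$$
\iint\varphi\,\mathcal T\Psi(T)\,dx\,dv+\iint\varphi\,\mathcal T\Psi\,dv\,d\pi=\iint\varphi\Psi\,dv\,d\pi. \tag{6.4}
$$
We also have
$$
\iint\varphi\,\mathcal T^<\Psi\,dv\,d\pi\le\frac1{12}\iint\varphi\Psi\,dv\,d\pi,\qquad
\iint\varphi f_{\rm in}\,dv\,d\pi\le\iint\varphi f(0)\,dx\,dv. \tag{6.5}
$$
The quantities
$$
Y=\int_{\mathcal B}e\,d\pi,\qquad P=\int_{\mathcal C}p\,d\pi,\qquad V=\pi(\mathcal C)
$$
are finite. We shall bound them independently of $T$. By (3.7) and the first inequality in (6.1),
$$
V\le C+\sigma_0^{-2}e^{-c_1/\sigma_0^2}P. \tag{6.6}
$$

### Step 3. What leaves the cold set must have entered it

Let $m$ be $\rho$ or $e$. Since $m[F]=m[f]$, (6.4) gives $\int m[f_{\mathcal C}]\,d\pi\le\int_{\mathcal C}m[f]\,d\pi$. Equivalently,
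$$
J_m:=\int_{\mathcal W}m[f_{\mathcal C}]\,d\pi\le\int_{\mathcal C}m[f-f_{\mathcal C}]\,d\pi .
$$
Insert $f-f_{\mathcal C}=f_{\rm in}+f^<_{\mathcal G}+f^>_{\mathcal W}+f^<_{\mathcal B}$ to get
$$
J_e\le E+C\sigma_0^{-N}V+Y/12.
$$
By (6.2) and (6.5), $Y\le3(E+J_e+Y/12)$. These two inequalities give
$$
Y\le C\sigma_0^{-N}(1+V). \tag{6.7}
$$
Next insert $f-f_{\mathcal C}=f_{\rm in}+f_{\mathcal G}+f_{\mathcal B}$. Since $\rho\le\sigma_0^{-2}e$ on $\mathcal B$,
$$
J_\rho\le M+C\sigma_0^{-N}V+\sigma_0^{-2}Y\le C\sigma_0^{-N}(1+V). \tag{6.8}
$$

### Step 4. The pressure in the cold set is integrable in time

Apply (6.4) with $\Psi=\sigma^2\mathbf 1_{\mathcal C}F$ and $\varphi=1$:
$$
P\le\sigma_0^2M+\iint\mathcal T(\sigma^2\mathbf 1_{\mathcal C}F)\,dv\,d\pi .
$$
The last term is an integral over flights from $(t-s,x-sv')\in\mathcal C$ to $(t,x)$. Let $\sigma_-$ and $\sigma_+$ be the values of $\sigma$ at departure and at arrival. Each flight has weight $\sigma_-^2$. We cover the flights by four classes.

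1. *Flights with $s<\delta$.* By (6.5), they contribute at most $P/12$.
2. *Flights arriving in $\mathcal W$.* They contribute at most $\sigma_0^2J_\rho$.
3. *Flights arriving in $\mathcal C$ with $\sigma_+\ge2\sigma_-$.* They contribute at most $\frac14\int_{\mathcal C}\sigma^2\rho[f_{\mathcal C}]\,d\pi\le P/4$.
4. *Flights with $s\ge\delta$ and $\sigma_+<2\sigma_-$.*

For the fourth class, use the departure point $y=x-sv'$ as the spatial variable. Let $\rho,\sigma$ denote the fields at $(t-s,y)\in\mathcal C$. By (3.3) and (6.1),
$$
\int F(t-s,y,v)\,\mathbf 1_{y+sv'\in Z(t,2\sigma)}\,dv\le C\rho\sigma^{-n}\big(\sigma^2D(t)+e^{-c/\sigma^2}\big).
$$
So this class contributes at most
$$
C\int_0^T\!\!\int_0^te^{-\nu_0s}\int_{\mathcal C_{t-s}}\Big(\rho\sigma^{4-n}D(t)+p\,\sigma^{-n}e^{-c/\sigma^2}\Big)dy\,ds\,dt\le C+C\sigma_0^{-n}e^{-c/\sigma_0^2}P .
$$
This is the only place where we use $n\le4$.

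Adding the four contributions and using (6.6) and (6.8),
$$
P\le C\sigma_0^{-N}+\Big(\frac13+C\sigma_0^{-N}e^{-c/\sigma_0^2}\Big)P .
$$
Fix $\sigma_0$ so small that the bracket is at most $1/2$. Then $P$, $V$ and $Y$ are bounded independently of $T$. Since $p_*\le p\le e$, we obtain, over the whole time axis,
$$
\iint_{\mathcal B\cup\mathcal C}(1+p)\,\nu\,dx\,dt<\infty. \tag{6.9}
$$

### Step 5. No energy escapes

Let $\varphi_R(v)=(|v|-R)_+^2$. By (1.1),
$$
\iint\varphi_Rf(T)=\iint\varphi_Rf(0)+\iint\varphi_R(F-f)\,dv\,d\pi .
$$
The first term on the right tends to zero as $R\to\infty$.

The function $\varphi_R$ is convex, and its gradient is $2$-Lipschitz. Hence $\int\varphi_Rf\,dv\ge\rho\varphi_R(u)$ and $\int\varphi_RF\,dv\le\rho\varphi_R(u)+p$. The contribution of $\mathcal B\cup\mathcal C$ is therefore at most
$$
\iint_{\mathcal B\cup\mathcal C}\min\Big(p,\int\varphi_RF\,dv\Big)\,\nu\,dx\,dt .
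$$
This bound is independent of $T$. It tends to zero by (6.9) and dominated convergence.

By (6.4), the contribution of $\mathcal G$ is at most
$$
\int_{\mathcal G}\!\int\varphi_R(F-f_{\mathcal G})\,dv\,d\pi=\iint\varphi_Rf_{\mathcal G}(T)+\int_{\mathcal B\cup\mathcal C}\int\varphi_Rf_{\mathcal G}\,dv\,d\pi .
$$
By (6.3) and (6.9), this is at most $C\int\varphi_R\langle v\rangle^{-q}dv$, which also tends to zero.

So $\{f(t)\}_{t\ge0}$ is tight. By (2.7), so is $\{F(t)\}_{t\ge0}$.

### Step 6. Convergence

By (2.3), $\|F-f\|_{L^1}\le2\sqrt{MD}$. Tightness and (3.7) then give, for each fixed $T$,
$$
\int_{t_0}^{t_0+T}\|F-f\|_{L^1_2}\,dt\to0\qquad(t_0\to\infty). \tag{6.10}
$$
Let $\varepsilon>0$. For large $\ell$, the mass of $f$ in $\{f>\ell\mu\}$ is at most $H_0/(\log\ell-1)$. Using tightness, we can therefore choose $G=\ell\mu$ with $\sup_t\|(f(t)-G)_+\|_{L^1_2}\le\varepsilon$.

By (4.3), Lemma 3.4, (2.6) and (6.10),
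$$
\frac1T\int_{t_0}^{t_0+T}\|f-\mu\|_{L^1_2}\,dt\le C\varepsilon+C_G(H_0/T)^{1/2}+o(1)\qquad(t_0\to\infty).
$$
Since $S(t)$ is an isometry that fixes $\mu$, (4.3) and (6.10) show that the integrand varies by $o(1)$ over the window. Hence
$$
\limsup_{t\to\infty}\|f(t)-\mu\|_{L^1_2}\le C\varepsilon+C_G(H_0/T)^{1/2}.
$$
Let $T\to\infty$ and then $\varepsilon\to0$. ∎

## 7. Proof of Theorem 2(c)

Let $f_0$ be the local Maxwellian on $\mathbb T^3$ with
$$
u=0,\qquad p=1,\qquad \rho_0(x)=1+|x|^{-3}\big|\log|x|\big|^{-3}\mathbf 1_{|x|<1/4}.
$$
Then $\sigma=\rho_0^{-1/2}\le1$, so all velocity moments are finite. The entropy is finite because $\rho_0\log\rho_0\in L^1$.

For $q=11/2$ we have $|f_0|_q=C\rho_0\sigma^{5/2}=C\rho_0^{-1/4}\le C$. By Lemma 3.2, every solution satisfies $f\le Ce^{Kt}|v|^{-11/2}$, where now $K=K_{11/2}$. Hence, for every $r>0$,
$$
e(t,x)\le r^2\rho(t,x)+Ce^{Kt}r^{-1/2}.
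$$
For small $\ell$, take $r=\ell^{6/5}$ and integrate:
$$
\int_{|x|\le2\ell}e(t,x)\,dx\le Ce^{Kt}\ell^{12/5}.
$$

Let $0\le\chi\le1$ be smooth, equal to $1$ on $B(0,1)$ and supported in $B(0,2)$. Put $I(t)=\int\rho(t,x)\chi(x/\ell)\,dx$. Local conservation of mass and momentum gives $I'(0)=0$ and
$$
|I''(t)|=\ell^{-2}\Big|\iint f\,v\otimes v:(\nabla^2\chi)(x/\ell)\Big|\le Ce^{Kt}\ell^{2/5}.
$$
Also $I(0)\ge2\pi|\log\ell|^{-2}$. Therefore
$$
\|f(t)-\mu\|_{L^1}\ge I(t)-C\ell^3\ge2\pi|\log\ell|^{-2}-Ce^{Kt}\ell^{2/5}.
$$
The choice $\ell=e^{-5Kt}$ proves the claim. ∎

## 8. Proof of Theorem 3

Here $q$ is the exponent in Theorem 3. By Lemma 3.2, $f\le C_T\langle v\rangle^{-q}$ on each interval $[0,T]$.

**Part 1.** Move the time origin to $t_*$. The function $f_{\rm in}$ now has bounded energy density. So we can repeat the proof of Proposition 4.1 with $f^\flat=f_{\rm in}$ and $f^\sharp=0$. Then (4.2) gives $Y=0$, and $F$ is bounded by a fixed Gaussian for all times. Together with smoothness near $\bar U$, this gives
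$$
|F-\mu|\le C|U[f]-\bar U|\,\langle v\rangle^{-q}.
$$

Let $W(t)=\|U[f(t)]-\bar U\|_{L^\infty_x}$, which is a bounded function. By (2.8),
$$
|f-\mu|\le Ce^{-\nu_0t}\langle v\rangle^{-q}+\mathcal T|F-\mu|. \tag{8.1}
$$
Multiply by $\langle v\rangle^2$ and integrate in $v$. For flights with $s\ge\varepsilon$, use (3.2), the bound $\Lambda_s[\langle v\rangle^{2-q}]\le C(1+s^{-n})$, and (1.3). With $\lambda'=\frac12\min(\lambda,\nu_0)$, we get
$$
W(t)\le C_\varepsilon e^{-\lambda't}+C\int_{(t-\varepsilon)_+}^tW(\tau)\,d\tau.
$$
For small $\varepsilon$ this gives $W(t)\le Ce^{-\lambda't}$, as after (4.2). Now (8.1) gives the claim.

**Part 2.** Return to the original time origin. By (2.8), any solution satisfies $f\ge ce^{-\nu_1t}$ on $\mathbb T^n\times B$. For fermions, $1-f$ satisfies the same bound.

On a bounded time interval, these bounds and $f\le C_T\langle v\rangle^{-q}$ confine $f(t,x,\cdot)$ to a weak-$*$ compact set of admissible functions, none of which is zero or saturated. The moments are continuous on this set. So $U[f]$ stays in a compact subset of $\mathcal U^\circ$.

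Given two solutions and $T$, choose $\chi\in C_c^\infty(\mathcal U^\circ)$ equal to $1$ near the ranges of their moments on $[0,T]$. Set $\tilde\nu=\chi\nu$ and $\Gamma(U,v)=\tilde\nu(U)(F_U-\mu)$. For both solutions, $g=f-\mu$ satisfies
$$
\partial_tg+v'\cdot\nabla_xg+\tilde\nu(U)g=\Gamma(U,v),\qquad U=\bar U+U[g]. \tag{8.2}
$$
The nonlinearity is locally Lipschitz for the norm $\|\langle v\rangle^qg\|_\infty$. Gronwall's lemma gives uniqueness.

**Part 3.** By Parts 1 and 2, a single cutoff $\chi$ works for all times. Picard iteration for (8.2) gives a local solution with $k$ bounded weighted $x$-derivatives. It coincides with $g$, and it persists as long as these derivatives stay bounded.

Let $Z_k=\max_{|\alpha|=k}\|\langle v\rangle^q\partial_x^\alpha g\|_\infty$. We use the interpolation inequality
$$
Z_j\le C_kZ_0^{1-j/k}Z_k^{j/k}\qquad(0\le j\le k).
$$
Differentiate the nonlinearity of (8.2) $k$ times in $x$. The terms containing a derivative of $g$ or $U$ of order $k$ are bounded by $C_3Z_k$, with $C_3$ independent of $k$. Every other term contains at least two differentiated factors, whose orders add up to $k$. By interpolation, such a term is bounded by $C_kZ_0Z_k$. Thus
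$$
Z_k(t)\le Z_k(0)+\int_0^t(C_3+C_kZ_0)Z_k\,d\tau.
$$
Since $Z_0\le Ce^{-\lambda't}$, we get $Z_k\le C_ke^{C_3t}$ for every $k$. Interpolating with $k$ large gives $Z_j\le C_je^{-\lambda't/2}$ for every $j$.

Since $\Gamma(\bar U,\cdot)=0$, every $(x,v)$-derivative of $\Gamma(U,v)$ is $O(e^{-\lambda't/2})$ with every polynomial weight. Now regard (8.2) as a linear equation for $g$. Its damping is at least $\nu_0$ for $t\ge t_*$. Apply $\partial_x^\alpha\partial_v^\beta$. Each commutator term has either fewer $v$-derivatives, or the same $v$-derivatives and fewer $x$-derivatives. Induction on $|\beta|$, and for fixed $|\beta|$ on $|\alpha|$, gives the claimed decay. Time derivatives are obtained from the equation. ∎

## 9. Existence

For completeness we construct solutions on the torus, by the compactness method used in [10] and [3].

**Proposition 9.1.** *Let $\nu=\nu(U)$ be continuous on $\mathcal U$ and satisfy (1.2). Every admissible $f_0\in L^1_2$ with $H_0<\infty$ is the datum of a solution.*

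*Proof.* Choose $\Theta$ as in Section 2 with $\iint\Theta(|v|^2)f_0<\infty$. Put
$$
\mathcal J(g)=H(g)+\iint\big(1+\Theta(|v|^2)\big)g .
$$
By (2.2) and (2.7), $\mathcal J(F[g])\le C_4\mathcal J(g)$.

Let $\mathcal S$ be the set of admissible $g(t,x,v)$ on $0<t<1$ with $\mathcal J(g(t))\le\mathcal J(f_0)e^{C_4\nu_1t}$ for a.e. $t$. It is convex. By the Dunford–Pettis theorem and Fatou's lemma, it is weakly compact in $L^1(0,1;L^1_2)$. So $U[\mathcal S]$ is closed and convex in $L^1_{t,x}$.

For $U\in U[\mathcal S]$, let $f$ solve the linear problem
$$
\partial_tf+v'\cdot\nabla_xf=\nu(U)(F_U-f),\qquad f(0)=f_0.
$$
By (2.8) and convexity, $f$ is admissible and $\mathcal J(f(t))\le\mathcal J(f_0)+\nu_1\int_0^t\mathcal J(F_U)$. Hence $f\in\mathcal S$.

The map $U\mapsto U[f]$ is continuous. This follows from Lemma 2.1, the identity $\int\langle v\rangle^2F_U\,dv=\rho+e$, and generalized dominated convergence.

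Its image is relatively compact. Indeed, the $L^1$ averaging lemma [5] states that if $f$ and $(\partial_t+v'\cdot\nabla_x)f$ range over weakly compact subsets of $L^1$, then the averages of $f$ against bounded compactly supported functions of $v$ are relatively compact in $L^1_{\rm loc}$. The bound on $\mathcal J$ controls large velocities and the ends of the time interval.

Schauder's theorem gives a solution on $[0,1]$ with $\mathcal J(f(1))<\infty$. Repeating the construction on successive unit intervals gives a global solution. ∎

## References

1. G.-C. Bae and S.-B. Yun, *Quantum BGK model near a global Fermi–Dirac distribution*, arXiv:1809.07790.
2. G.-C. Bae, G. Ko, D. Lee and S.-B. Yun, *Large amplitude problem of BGK model: relaxation to quadratic nonlinearity*, arXiv:2301.09857.
3. Y.-P. Choi, B.-H. Hwang and S. Song, *Global mild solutions and the semiclassical limit for the Fermi–Dirac BGK model*, arXiv:2609.08142.
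4. L. Desvillettes, *Convergence to equilibrium in large time for Boltzmann and B.G.K. equations*, Arch. Rational Mech. Anal. 110 (1990), 73–91.
5. F. Golse, P.-L. Lions, B. Perthame and R. Sentis, *Regularity of the moments of the solution of a transport equation*, J. Funct. Anal. 76 (1988), 110–125.
6. Y. Guo, *Decay and continuity of the Boltzmann equation in bounded domains*, Arch. Rational Mech. Anal. 197 (2010), 713–809.
7. D. Lee, *Constructive trend to equilibrium for low-regularity Boltzmann and BGK equations*, arXiv:2611.23902.
8. X. Lu, *On spatially homogeneous solutions of a modified Boltzmann equation for Fermi–Dirac particles*, J. Stat. Phys. 105 (2001), 353–388.
9. C. Mouhot and C. Villani, *Regularity theory for the spatially homogeneous Boltzmann equation with cut-off*, Arch. Rational Mech. Anal. 173 (2004), 169–212.
10. B. Perthame, *Global existence to the BGK model of Boltzmann equation*, J. Differential Equations 82 (1989), 191–205.
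11. B. Perthame and M. Pulvirenti, *Weighted $L^\infty$ bounds and uniqueness for the Boltzmann BGK model*, Arch. Rational Mech. Anal. 125 (1993), 289–295.
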